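# The Dirichlet problem for the special Lagrangian potential equation with arbitrary variable phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** Harvey and Lawson solved the Dirichlet problem for $\operatorname{tr}\arctan D^2u=\psi(x)$ on pseudoconvex domains when $\psi$ is constant or avoids the special values $(n-2k)\pi/2$. They asked what happens for general $\psi$, and uniqueness is now known to fail. We prove that on strictly convex domains existence nevertheless holds for every continuous phase. We prove comparison for every phase with an Osgood modulus of continuity, in particular for every Lipschitz phase, and solve the Dirichlet problem for these phases under the pointwise Harvey–Lawson boundary condition. The Osgood condition is exactly sharp.

## 1. Introduction

Let $n\ge2$. For a symmetric $n\times n$ matrix $X$ put $F(X)=\sum_i\arctan\lambda_i(X)$. Let
$$\theta_k=(n-2k)\tfrac{\pi}{2},\qquad 0\le k\le n .$$
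The numbers $\theta_1,\dots,\theta_{n-1}$ are the *special values*. A *phase* is a continuous function with values in $(-n\pi/2,n\pi/2)$. On a bounded domain $\Omega\subset\mathbb R^n$ we study
$$F(D^2u)=\psi(x)\ \text{ in }\Omega,\qquad u=\varphi\ \text{ on }\partial\Omega. \tag{DP}$$

A *subsolution* is an upper semicontinuous function $u$ such that $F(D^2\zeta(x))\ge\psi(x)$ whenever $\zeta\in C^2$ touches $u$ from above at $x$. Supersolutions are defined symmetrically. A solution of (DP) is a function in $C(\overline\Omega)$ that is both and equals $\varphi$ on $\partial\Omega$.

### Boundary convexity

Suppose $\partial\Omega$ is $C^2$. Let $\nu$ be the inner unit normal and $d$ the distance to $\partial\Omega$. Let $\kappa_1\le\dots\le\kappa_{n-1}$ be the principal curvatures, positive for a ball, and set $\kappa_n=+\infty$.

Given $\theta\in(\theta_n,\theta_0)$, choose $k$ with $\theta_k\le\theta<\theta_{k-1}$. The boundary is *strictly $\theta$-convex* at a point if one of the following holds there:

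- **Type I:** $\kappa_k>0$.
- **Type II:** $\theta=\theta_k$ and $\kappa_k=0<\kappa_{k+1}$.
- **Type III:** $\theta=\theta_k$, $\ \kappa_k<0<\kappa_{k+1}$, and $\sum_{i=1}^{n-1}1/\kappa_i<0$.

This is the pseudoconvexity computed by Harvey and Lawson [HL2, Theorems 2.1 and 4.1]. Directly from the definition,
$$\text{strict $\theta$-convexity implies strict $\theta'$-convexity of type I for all }\theta'<\theta. \tag{1}$$

### Previous results

The main existence theorem of Harvey and Lawson [HL2, Theorem 5.1], building on [HL1], says that (DP) is uniquely solvable for all continuous $\varphi$ if $\psi\equiv\theta$ is constant and $\partial\Omega$ is smooth and strictly $|\theta|$-convex.

Cirant and Payne [CP] proved comparison for phases that avoid the special values. From this, [HL2, Theorem 6.2] obtains unique solvability for such phases, extending Dinew–Do–Tô [DDT]. The case of a general phase is posed as an open question in [HL2, §6].

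In the range $\psi\ge\theta_1$, the level sets of $F$ are convex and there is a regularity theory. Bhattacharya–Mooney–Shankar [BMS] solved (DP) in this range for $C^2$ phases on uniformly convex domains. Chen–Zhou–Zhu [CZZ], using estimates of Ding [D], proved for $n\geq3$ that solutions are locally $C^{2,\alpha}$ when $\psi\ge\theta_1$ is Lipschitz.

For phases that cross a special value, Brustad [B] showed that comparison can fail. Bhattacharya and Ogden [BO] then constructed continuous phases for which (DP) on a ball has a continuum of solutions. I know of no earlier existence or comparison theorem in general dimension that covers all smooth phases.

### New results

A *modulus* is a continuous, concave, nondecreasing function $\omega$ on $[0,\infty)$ with $\omega(0)=0$ and $\omega(t)>0$ for $t>0$. It is *Osgood* if
$$\int_0^1\frac{dt}{\omega(t)}=\infty .$$
Lipschitz and log-Lipschitz moduli are Osgood.

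**Theorem A (existence).** *Let $\Omega$ be a bounded $C^2$ domain and $\psi$ a phase on $\overline\Omega$. Assume:*

**(P)** *$\partial\Omega$ is strictly $|\psi(x)|$-convex at each $x\in\partial\Omega$.*

**(N)** *If this convexity is of type II or III at $x_0$, there is an Osgood modulus $\omega$ with $|\psi(y+s\nu(y))-\psi(y)|\le\omega(s)$ for all $y\in\partial\Omega$ near $x_0$ and all small $s\ge0$.*

*Then (DP) has a solution for every $\varphi\in C(\partial\Omega)$. In fact it has a largest solution, given by Perron's formula, and a smallest solution.*

*In particular, if $\kappa_1>0$ on $\partial\Omega$, then (DP) is solvable for every continuous phase and all continuous boundary data.*

**Theorem B (comparison).** *Let $\Omega$ be a bounded open set and $\psi$ a phase on $\Omega$. Assume:*

**(O)** *For each $x_0\in\Omega$ at which $\psi$ takes a special value, there are a unit vector $e$ and an Osgood modulus $\omega$ with $|\psi(x+te)-\psi(x)|\le\omega(|t|)$ whenever $x$ and $x+te$ are near $x_0$.*

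*If $u\in USC(\overline\Omega)$ is a subsolution, $v\in LSC(\overline\Omega)$ is a supersolution, and $u\le v$ on $\partial\Omega$, then $u\le v$ in $\Omega$.*

Condition (O) restricts $\psi$ in one direction only. Combining the two theorems gives the following.

**Corollary.** *If the phase $\psi$ has an Osgood modulus of continuity on $\overline\Omega$ and (P) holds, then (DP) has exactly one solution for every $\varphi\in C(\partial\Omega)$.*

There is no restriction on the range of the phase. Conditions (N) and (O) are trivial for constant phases and vacuous for phases that avoid the special values. Thus Theorems A and B contain both Theorem 5.1 and Theorem 6.2 of [HL2].

**Theorem C (sharpness).** *Let $\Omega$ be a bounded $C^2$ domain and $1\le k\le n-1$.*

*(i) Suppose $\kappa_1>0$ on $\partial\Omega$, and let $\omega_1,\dots,\omega_n$ be any non-Osgood moduli. There are a polynomial $\varphi$ and a phase $\psi$ on $\mathbb R^n$ with*
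$$|\psi-\theta_k|\le1,\qquad |\psi(x+te_i)-\psi(x)|\le\omega_i(|t|)\quad(1\le i\le n),$$
*for which (DP) has a continuum of solutions.*

*(ii) Suppose $\kappa_k(x_0)<0$ at some $x_0\in\partial\Omega$. Let $\psi$ be a phase on $\overline\Omega$ with $\psi\ge\theta_k+\omega(d)$ near $x_0$, where $\omega$ is a non-Osgood modulus. Then (DP) has no solution for $\varphi=-T|x-x_0|^2$ when $T$ is large.*

These results have three consequences.

1. Uniqueness holds for all phases with partial moduli $\omega_1,\dots,\omega_n$ **if and only if** at least one $\omega_i$ is Osgood. For example, it holds for the modulus $t\log(1/t)$ and fails for $t\log^{1+\varepsilon}(1/t)$.

2. If $|\psi(x_0)|>\theta_k$, then $\kappa_k(x_0)\ge0$ is necessary for solvability with all data. Indeed, one of $\pm\psi$ exceeds $\theta_k+\sqrt d$ near $x_0$, and $F$ is odd. So at non-special boundary values, (P) is optimal up to strictness.

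3. Suppose $\theta_k\ge0$ and $\partial\Omega$ is strictly $\theta_k$-convex with a point of type III. A thin tube about a round $k$-sphere is an example. For $\psi=\theta_k+\min\{\omega(d),1\}$, the problem is solvable for all continuous data **if and only if** $\omega$ is Osgood.

Section 7 adds a global Hölder regularity result.

The main idea is as follows. Adding a convex quadratic to a subsolution raises its phase by a definite amount unless all Hessian eigenvalues are large. A sup-convolution in a single direction raises the phase in that remaining case. Used together, the two operations give a gain that is independent of the Hessian.

## 2. A two-point inequality

The function $F$ is smooth, odd and increasing, with derivative $DF(X)=(I+X^2)^{-1}$. The following lemma can be viewed as a one-direction version of the Lewy–Yuan rotation [Y].

**Lemma 1.** *Let $0<s\le1$ and let $e$ be a unit vector. Suppose the symmetric matrices $X,Y$ satisfy*
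$$\langle X\xi,\xi\rangle+s|\xi|^2\le\langle Y(\xi+te),\xi+te\rangle+\frac{t^2}{s}\qquad\text{for all }\xi\in\mathbb R^n,\ t\in\mathbb R. \tag{2}$$
*Then $F(Y)-F(X)\ge s/3$.*

*Proof.* Put $a=\langle Ye,e\rangle$. Taking $\xi=0$ gives $1+sa\ge0$, so $1+\tau a>0$ for $0\le\tau<s$. For these $\tau$ define
$$Y_\tau=Y-\frac{\tau}{1+\tau a}\,Ye\otimes Ye,\qquad W_\tau=Y_\tau-\tau I .$$
For $0<\tau<s$, completing the square gives
$$\langle Y_\tau\xi,\xi\rangle=\min_t\Big\{\langle Y(\xi+te),\xi+te\rangle+\frac{t^2}\tau\Big\}.$$
Hence (2) gives $X+sI\le Y_\tau$, and so $X\le W_\tau$.

Since $Y_\tau e=Ye/(1+\tau a)$, we have $\frac{d}{d\tau}W_\tau=-I-Y_\tau e\otimes Y_\tau e$. The positive matrix $G=(I+W_\tau^2)^{-1}$ commutes with $Y_\tau=W_\tau+\tau I$. Therefore
$$-\frac{d}{d\tau}F(W_\tau)=\operatorname{tr}G+\langle GY_\tau e,Y_\tau e\rangle\ge\langle G(I+Y_\tau^2)e,e\rangle\ge\inf_{\lambda\in\mathbb R}\frac{1+(\lambda+\tau)^2}{1+\lambda^2}\ge\frac13 .$$
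The last step uses $1+\lambda^2\le1+2\tau^2+2(\lambda+\tau)^2$ and $\tau\le1$.

Since $W_0=Y$, we obtain $F(X)\le F(W_\tau)\le F(Y)-\tau/3$. Let $\tau\uparrow s$. ∎

**Lemma 2.** *Let $u$ be a subsolution for a phase $\psi_1$ near $\bar x$, and $v$ a supersolution for a phase $\psi_2$ near $\bar y$. Let $q$ be a quadratic polynomial with $D^2q=\delta I$, where $0<\delta\le1$. Let $\phi$ be $C^2$ near $\bar x-\bar y$, and suppose that*
$$u(x)+q(x)-v(y)-\phi(x-y)$$
*has a local maximum at $(\bar x,\bar y)$. Then:*

*(a) There is a symmetric matrix $X$ with $\psi_1(\bar x)\le F(X)\le F(X+\delta I)\le\psi_2(\bar y)$.*

*(b) If $0<s\le\delta$ and $\partial_e^2\phi(\bar x-\bar y)<1/s$ for some unit vector $e$, then*
$$\psi_2(\bar y)-\psi_1(\bar x)\ge s/3.$$

*Proof.* Let $Z=D^2\phi(\bar x-\bar y)$ and $\eta>0$. The theorem on sums [CIL, Theorem 3.2] provides a matrix $X+\delta I$ from the closed superjet of $u+q$ at $\bar x$, and a matrix $Y$ from the closed subjet of $v$ at $\bar y$, such that
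$$\langle (X+\delta I)\xi,\xi\rangle-\langle Y\xi',\xi'\rangle\le\langle(Z+2\eta Z^2)(\xi-\xi'),\xi-\xi'\rangle\qquad\text{for all }\xi,\xi'.$$
By continuity of $F$, $\psi_1$ and $\psi_2$, we have $F(X)\ge\psi_1(\bar x)$ and $F(Y)\le\psi_2(\bar y)$.

Taking $\xi'=\xi$ proves (a). For (b), choose $\eta$ so that $\langle Ze,e\rangle+2\eta|Ze|^2\le1/s$. Taking $\xi'=\xi+te$ gives (2), and Lemma 1 applies. ∎

## 3. Proof of Theorem B

Suppose $u-v$ is positive somewhere. For small $\delta\in(0,1]$, the function $u-v+\delta|x|^2$ attains its maximum over $\overline\Omega$ at some $x_0\in\Omega$. Put
$$q(x)=\delta|x|^2-\tfrac\delta2|x-x_0|^2 .$$
Then $D^2q=\delta I$, and $x_0$ is the only maximum point of $u+q-v$. Let $Q\subset\Omega$ be a small closed cube centered at $x_0$.

We will choose $C^2$ functions $\phi_j$ with
$$\phi_j\ge0,\qquad \phi_j(0)=0,\qquad \inf_{|z|\ge r}\phi_j(z)\to\infty\quad\text{for each }r>0. \tag{3}$$
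Let $(x_j,y_j)$ maximize $u(x)+q(x)-v(y)-\phi_j(x-y)$ over $Q\times Q$. Comparison with the value at $(x_0,x_0)$ gives
$$\phi_j(x_j-y_j)\le C_0:=\max_Q(u+q)-\min_Qv-(u+q-v)(x_0). \tag{4}$$
Thus $x_j-y_j\to0$. By semicontinuity, every limit point of $(x_j)$ maximizes $u+q-v$. Hence $x_j,y_j\to x_0$, and Lemma 2 applies for large $j$.

**Case 1: $\psi(x_0)$ is not special.** This is the case treated in [CP]. Take $\phi_j=j|z|^2$. Lemma 2(a) gives matrices $X_j$ with
$$F(X_j)\to\psi(x_0),\qquad F(X_j+\delta I)-F(X_j)\to0.$$
The second relation forces $|\lambda_i(X_j)|\to\infty$ for every $i$. Then $\psi(x_0)\in\{\theta_0,\dots,\theta_n\}$, a contradiction.

**Case 2: $\psi(x_0)$ is special.** Choose coordinates with $e=e_1$ and write $z=(z_1,z')$. Take $Q$ parallel to the axes and so small that (O) holds in $Q$. Define $h_j\in C^2(\mathbb R)$ by
$$h_j(0)=h_j'(0)=0,\qquad h_j''(t)=\frac1{8\,\omega(|t|+1/j)} .$$
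This function is even and convex. For each $r>0$, the Osgood condition gives
$$h_j(r)\ge\frac r2\,h_j'(r/2)=\frac r{16}\int_{1/j}^{r/2+1/j}\frac{dt}{\omega(t)}\longrightarrow\infty .$$

By uniform continuity, choose $L_j\ge j$ so that $|\psi(x)-\psi(y)|\le\omega(1/j)$ whenever $x,y\in Q$ and $L_j|x-y|^2\le C_0$. The functions
$$\phi_j(z)=h_j(z_1)+L_j|z'|^2$$
satisfy (3).

Put $t_j=|(x_j-y_j)_1|$ and $m_j=\omega(t_j+1/j)$, so that $0<m_j\to0$. Move from $x_j$ to $y_j$ first along $e_1$ and then orthogonally to it. By (O) and (4),
$$\psi(y_j)-\psi(x_j)\le\omega(t_j)+\omega(1/j)\le2m_j .$$
On the other hand, $\partial_1^2\phi_j(x_j-y_j)=1/(8m_j)$. For large $j$ we may apply Lemma 2(b) with $s=7m_j\le\delta$. It gives
$$\psi(y_j)-\psi(x_j)\ge\tfrac73m_j,$$
a contradiction. ∎

## 4. Continuity of the Perron function without comparison

Let $\mathcal O\subset B_R(0)$ be open, let $\psi$ be any phase on $\overline{\mathcal O}$, and let $\varphi\in C(\partial\mathcal O)$. Let $\mathcal S$ be the set of $w\in USC(\overline{\mathcal O})$ that are subsolutions in $\mathcal O$ and satisfy $w\le\varphi$ on $\partial\mathcal O$. The *Perron function* is $u=\sup_{w\in\mathcal S}w$.

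Fix $\Lambda$ with
$$n\arctan(2\Lambda)>\max|\psi|. \tag{5}$$
Then $w_0=\Lambda|x|^2-C$ belongs to $\mathcal S$ for large $C$. Also, for $w\in\mathcal S$, the function $w+\Lambda|x|^2$ has no local maximum in $\mathcal O$. Hence $u$ is bounded.

Continuity of $u$ is usually deduced from comparison, which can fail here. We use instead a variant of Walsh's argument [W], with a sup-convolution by cones in place of translations.

**Proposition 3.** *Suppose that $u=\varphi$ on $\partial\mathcal O$ and that $u$ is continuous at each point of $\partial\mathcal O$. Then $u\in C(\overline{\mathcal O})$, and $u$ solves the equation in $\mathcal O$.*

*Proof.* The upper semicontinuous envelope $u^*$ of a bounded supremum of subsolutions is a subsolution [CIL, Lemma 4.2]. By hypothesis $u^*=\varphi$ on $\partial\mathcal O$, so $u=u^*\in\mathcal S$. If the lower envelope $u_*$ were not a supersolution, the bump lemma [CIL, Lemma 4.4] would give a larger element of $\mathcal S$. It therefore suffices to prove that $u$ is continuous.

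Fix $\delta\in(0,1]$. By compactness there is $\rho>0$ such that, for $x,y\in\overline{\mathcal O}$ with $|x-y|\le\rho$,
$$|\psi(x)-\psi(y)|\le\delta/3,\qquad\text{and}\qquad |u(x)-u(y)|\le\delta\ \text{ if $x$ or $y$ lies in }\partial\mathcal O. \tag{6}$$
Put $K=(1+\operatorname{osc}u)/\rho$ and $q(x)=\frac\delta2(|x|^2-R^2)\le0$. Define the Lipschitz function
$$W(y)=\max_{x\in\overline{\mathcal O}}\{u(x)+q(x)-K|x-y|\}-\delta .$$
We claim that $\max\{u,W\}\in\mathcal S$.

Suppose $W(\bar y)>u(\bar y)$, and let $\bar x$ attain the maximum defining $W(\bar y)$. Then
$$u(\bar x)-u(\bar y)>\delta+K|\bar x-\bar y| .$$
Thus $0<|\bar x-\bar y|<\rho$, and by (6) both points lie in $\mathcal O$. In particular, $W\le u$ on $\partial\mathcal O$.

Now let $\zeta\in C^2$ touch $\max\{u,W\}$ from above at $\bar y\in\mathcal O$. If $W(\bar y)\le u(\bar y)$, then $\zeta$ touches $u$ from above, so $F(D^2\zeta(\bar y))\ge\psi(\bar y)$.

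Otherwise $\zeta$ touches $W$ from above. With $\bar x$ as before, the function
$$u(x)+q(x)-\zeta(y)-K|x-y|$$
has a local maximum at $(\bar x,\bar y)$. The cone $\phi(z)=K|z|$ is smooth near $\bar x-\bar y\ne0$, and its second derivative in the radial direction is zero. Apply Lemma 2(b) with $v=\zeta$, $\psi_2=F(D^2\zeta)$ and $s=\delta$. Together with (6), it gives
$$F(D^2\zeta(\bar y))\ge\psi(\bar x)+\delta/3\ge\psi(\bar y).$$
This proves the claim.

By maximality, $W\le u$. Therefore
$$u(x)-u(y)\le\delta(1+R^2/2)+K|x-y|\qquad\text{for all }x,y\in\overline{\mathcal O}.$$
For every $\delta\in(0,1]$ this holds with some finite $K$, so $u$ is uniformly continuous. ∎

## 5. Barriers and the proof of Theorem A

We use two preliminary facts.

First, $d$ is $C^2$ near $\partial\Omega$. If $y$ is the boundary point nearest to $x$, then $-D^2d(x)$ has eigenvalue $0$ in the direction $Dd$. Its other eigenvalues are $\kappa_i(y)/(1-d\kappa_i(y))$ [GT, §14.6].

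Second, if $\omega$ is a modulus, then so is $\tilde\omega(t)=\int_1^2\omega(\tau t)\,d\tau$. It is $C^1$ on $(0,\infty)$ and satisfies $\omega\le\tilde\omega\le2\omega$. By concavity, $\tilde\omega'$ has a positive lower bound near $0$. Hence $\tilde\omega'(t)/\tilde\omega(t)\to\infty$ as $t\downarrow0$.

**Lemma 4.** *Assume (P) and (N). Let $\chi$ be $\psi$ or $-\psi$, and let $x_0\in\partial\Omega$. For every sufficiently small $r>0$ and every $M>0$, there are $\rho>0$ and a continuous function $\beta$ on*
$$V=\{x\in\overline\Omega:\ |x-x_0|\le r,\ d(x)\le\rho\}$$
*such that:*

1. *$\beta\le0$ and $\beta(x_0)=0$;*
2. *$\beta\le-M$ where $|x-x_0|=r$ or $d=\rho$;*
3. *in the interior of $V$, $\beta$ is $C^2$ and $F(D^2\beta)>\chi$.*

*Proof.* By (1), the boundary is strictly $\chi(y)$-convex at every $y\in\partial\Omega$. If this convexity is of type II or III at $x_0$, then $\chi(x_0)=|\psi(x_0)|$, and (N) supplies an Osgood modulus $\omega$. If it is of type I, put $\omega(t)=t$. Replacing $\omega$ by $\tilde\omega$, we may assume that $\omega$ is $C^1$ on $(0,\infty)$ and that $\omega'/\omega\to\infty$ at $0$.

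Let $k$ satisfy $\theta_k\le\chi(x_0)<\theta_{k-1}$.

**Step 1: choice of constants.** Choose nonzero numbers $b_i<\kappa_i(x_0)$, $1\le i\le n$, as follows.

- In type I, take $b_k,\dots,b_n>0$.
- In types II and III, take $b_1,\dots,b_k<0<b_{k+1},\dots,b_n$ with $\sum_i1/b_i<0$. In type II this is achieved by taking $b_k$ close to $0$. In type III, take $b_n$ large and the other $b_i$ close to $\kappa_i(x_0)$.

Let $f(t)=\sum_i\arctan(tb_i)$. In type I we have $\lim_{t\to\infty}f(t)\ge\theta_{k-1}$, and we set $c=1$. In types II and III,
$$f(t)=\theta_k-\frac1t\sum_i\frac1{b_i}+O(t^{-3}),$$
so there is $c>0$ with
$$f(t)>\theta_k+c/t\qquad\text{for all large }t. \tag{7}$$

Let $\Gamma=\partial\Omega\cap\overline B_{2r}(x_0)$. Take $r$ so small that $\kappa_i>b_i$ on $\Gamma$ and $\chi<\theta_{k-1}$ on $\overline\Omega\cap\overline B_{2r}(x_0)$. In types II and III, require also that the inequality in (N) holds for $y\in\Gamma$ and $s\le r$.

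**Step 2: the barrier.** Put $A=2M/r^2$. For $0<\varepsilon<\rho$ define
$$g(s)=\int_0^s\frac{c\,d\tau}{\omega(\tau+\varepsilon)},\qquad \beta(x)=-g(d(x))-\frac A2|x-x_0|^2 .$$
Let $\rho$ be small and let $x$ be an interior point of $V$. Its nearest boundary point $y$ lies in $\Gamma$. Put
$$t=g'(d)=\frac{c}{\omega(d+\varepsilon)}\ge \frac{c}{\omega(2\rho)}.$$
The eigenvalues of $D^2\beta(x)$ are
$$\mu_i=\frac{t\kappa_i(y)}{1-d\kappa_i(y)}-A\ \ge\ t\kappa_i(y)-A\quad(i<n),\qquad \mu_n=t\,\frac{\omega'(d+\varepsilon)}{\omega(d+\varepsilon)}-A .$$

In what follows, limits and $o(1)$ terms refer to $\rho\to0$ and are uniform in $x$ and in $\varepsilon\in(0,\rho)$. We have $t\to\infty$. For small $\rho$ it follows that $\mu_i\ge tb_i$ for all $i$, and so $F(D^2\beta)\ge f(t)$. In type I this proves property 3.

**Step 3: types II and III.** By (N),
$$\chi(x)\le\chi(y)+\omega(d)\le\chi(y)+c/t. \tag{8}$$
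Since $\mu_i\to\infty$ for $i>k$, we also have
$$F(D^2\beta)\ge\theta_k+\frac\pi2+\arctan\mu_k-o(1). \tag{9}$$
Put $\gamma=\frac12(\frac\pi2-\arctan A)>0$. There are three possibilities for $y$.

- If $\chi(y)\le\theta_k$, then (7) and (8) give $F(D^2\beta)>\chi(x)$.
- If $\theta_k<\chi(y)<\theta_k+\gamma$, then $\kappa_k(y)>0$ by (1), so $\mu_k>-A$. Now (9) gives $F(D^2\beta)\ge\theta_k+2\gamma-o(1)$, while (8) gives $\chi(x)\le\theta_k+\gamma+o(1)$.
- The points $y\in\Gamma$ with $\chi(y)\ge\theta_k+\gamma$ form a compact set. By (1), $\kappa_k$ has a positive lower bound on it. For such $y$ we get $\mu_k\to\infty$, so (9) gives $F(D^2\beta)\ge\theta_{k-1}-o(1)>\chi(x)$.

Thus in every type we can fix $\rho$ so that property 3 holds for all $\varepsilon\in(0,\rho)$. Since $\omega$ is Osgood, we can then choose $\varepsilon$ with $g(\rho)\ge M$. Properties 1 and 2 follow. ∎

**Proof of Theorem A.** Let $u$ be the Perron function on $\Omega$, and let $w_0\in\mathcal S$ be the quadratic from Section 4. Fix $x_0\in\partial\Omega$ and $\eta>0$. Choose a small $r$ with $|\varphi-\varphi(x_0)|\le\eta$ on $\partial\Omega\cap\overline B_r(x_0)$, and take
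$$M>\sup|u|+\sup|w_0|+\sup|\varphi| .$$
Let $\beta_\pm$, defined on $V_\pm$, be the barriers of Lemma 4 for $\chi=\pm\psi$.

Consider the function equal to $\max\{w_0,\ \varphi(x_0)-\eta+\beta_+\}$ on $V_+$ and to $w_0$ elsewhere. By property 2, it equals $w_0$ near the relative boundary of $V_+$ in $\overline\Omega$. By properties 1 and 3, it therefore belongs to $\mathcal S$.

Next let $w\in\mathcal S$. Since $F(-D^2\beta_-)<\psi$, the function $w+\beta_-$ has no maximum in the interior of $V_-$. On $\partial V_-$ it is at most $\varphi(x_0)+\eta$.

These two observations give, near $x_0$,
$$\varphi(x_0)-\eta+\beta_+\ \le\ u\ \le\ \varphi(x_0)+\eta-\beta_- . \tag{10}$$
As $\eta$ is arbitrary, $u(x_0)=\varphi(x_0)$ and $u$ is continuous at $x_0$.

By Proposition 3, $u$ solves (DP), and it is the largest solution by construction. The negative of the Perron function for $(-\psi,-\varphi)$ is the smallest solution. ∎

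## 6. Proof of Theorem C

### Part (i)

The separated-variable functions below are modeled on those of [B] and [BO]. The use of corner terms and interlacing follows [BO].

Translate so that $0\in\Omega$. Let $\sigma_i=-1$ for $i\le k$ and $\sigma_i=1$ for $i>k$. Put
$$\alpha_i(t)=\min\{\omega_i(|t|),1/n\},\qquad \psi(x)=\sum_i\sigma_i\Big(\frac\pi2-\alpha_i(x_i)\Big).$$
Then $|\psi-\theta_k|\le1$. Moduli are subadditive, so $\psi$ has the required partial moduli.

Since $\omega_i$ is not Osgood, $\cot\alpha_i$ is locally integrable. Define even functions $g_i\in C^1(\mathbb R)\cap C^2(\mathbb R\setminus\{0\})$ by
$$g_i(0)=g_i'(0)=0,\qquad g_i''=\cot\alpha_i .$$
Then $g_i(t)/t^2\to\infty$ as $t\to0$. Hence no $C^2$ function touches $g_i$ from above at $0$.

**Claim.** *For all $a_1,\dots,a_n\ge0$, the function $U(x)=\sum_i\sigma_i\big(g_i(x_i)+a_i|x_i|\big)$ solves $F(D^2U)=\psi$ in $\mathbb R^n$.*

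Let $\zeta$ touch $U$ from above at $x$, and put $J=\{i:x_i\ne0\}$. By the preceding remark, $\sigma_i=-1$ for every $i\notin J$. The principal submatrix of $D^2\zeta(x)$ indexed by $J$ is at least $\operatorname{diag}(\sigma_ig_i''(x_i))_{i\in J}$. By Cauchy interlacing, the $|J|$ largest eigenvalues of $D^2\zeta(x)$ dominate the eigenvalues of this submatrix. Hence
$$F(D^2\zeta(x))\ge\sum_{i\in J}\sigma_i\Big(\frac\pi2-\alpha_i(x_i)\Big)-(n-|J|)\frac\pi2=\psi(x).$$
Reversing all signs gives the supersolution property and proves the claim.

Let $U^-$ correspond to $a_i=1$ for $i\le k$ and $a_i=0$ otherwise. Let $U^+$ correspond to $a_i=1$ for $i>k$ and $a_i=0$ otherwise. Then $U^\pm(0)=0$, and for some $c_0>0$,
$$U^+-U^-=\sum_i|x_i|\ge4c_0\quad\text{on }\partial\Omega.$$
Choose a polynomial $\varphi$ within $c_0$ of $(U^++U^-)/2$ on $\partial\Omega$. For every $c\in[-c_0,c_0]$,
$$U^-+c\le\varphi\le U^++c\quad\text{on }\partial\Omega .$$

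Let $u_c$ be the Perron function on $\mathcal O=\Omega\setminus\{0\}$, with data $\varphi$ on $\partial\Omega$ and $c$ at $0$. The function $U^-+c$ belongs to the Perron family.

Every point of $\mathcal O$ has a coordinate $x_i\neq0$, and $\alpha_i$ is locally Lipschitz away from $0$ by concavity. So (O) holds on $\mathcal O$, and Theorem B bounds every member of the Perron family by $U^++c$. Thus
$$U^-+c\le u_c\le U^++c. \tag{11}$$

In particular, $u_c(0)=c$ and $u_c$ is continuous at $0$. Every point of $\partial\Omega$ is of type I, and the local argument leading to (10) applies there unchanged. By Proposition 3, $u_c\in C(\overline\Omega)$, it equals $\varphi$ on $\partial\Omega$, and it solves the equation in $\mathcal O$.

Finally, (11) gives
$$u_c(te_n)\ge c+g_n(t),\qquad u_c(te_1)\le c-g_1(t).$$
No $C^2$ function can touch $u_c$ at $0$ from either side, so $u_c$ solves the equation in all of $\Omega$. These solutions are distinct because $u_c(0)=c$. ∎

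### Part (ii)

We adapt the classical nonexistence argument for equations of mean curvature type [GT, §14.4]. Replacing $\omega$ by $\tilde\omega/2$, we may assume that $\omega$ is $C^1$ on $(0,\infty)$.

Choose $r,c>0$ so that the following hold in $\Omega_r=\Omega\cap B_r(x_0)$:

- $d$ is $C^2$;
- $-D^2d$ has at least $k$ eigenvalues that are at most $-c$;
- $\psi\ge\theta_k+\omega(d)$.

Since $\omega$ is not Osgood, the function
$$g(s)=\frac kc\int_0^s\frac{d\tau}{\omega(\tau)}$$
is finite. Take $T\ge\Lambda$, with $\Lambda$ as in (5), so large that $Tr^2\ge g(r)+1$.

Suppose $u$ solves (DP) with $\varphi=-T|x-x_0|^2$. By (5), $u+T|x-x_0|^2$ has no interior maximum. Hence $u\le-T|x-x_0|^2$ on $\overline\Omega$.

Since $u(x_0)=0$, there is $p\in\Omega_r$ with $u(p)>-1/2$. Choose $L>0$ with $e^{-Ld(p)}<1/2$, and put
$$H(s)=g(s)+1-e^{-Ls}.$$
The function $u+H(d)$ is positive at $p$ and nonpositive on $\partial\Omega_r$. It therefore has a maximum at some $x\in\Omega_r$, where
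$$F\big(-D^2(H\circ d)(x)\big)\ge\psi(x).$$
At least $k$ eigenvalues of this matrix are at most $-cH'(d)\le-k/\omega(d)$. So the left side is at most
$$(n-k)\frac\pi2+k\Big(-\frac\pi2+\arctan\frac{\omega(d)}k\Big)<\theta_k+\omega(d)\le\psi(x),$$
a contradiction. ∎

## 7. Global Hölder regularity

Interior Hölder estimates in terms of the oscillation fail even for constant phases with $|\theta|<\theta_1$ [FLW]. Lemma 2 nevertheless gives global regularity, for all phase ranges and whether or not uniqueness holds.

**Proposition 5.** *Let $\Omega$ be a bounded $C^2$ domain with $\kappa_1>0$. Let $\varphi\in C^2(\mathbb R^n)$, and let $\psi\in C^{0,\alpha}(\overline\Omega)$ be a phase, with $0<\alpha<1$. Then every solution $u$ of (DP) belongs to $C^{0,\alpha}(\overline\Omega)$.*

*Proof.* By uniform convexity there is $C_1$ such that, for each $x_0\in\partial\Omega$,
$$\ell(x)=C_1\langle x-x_0,\nu(x_0)\rangle-|x-x_0|^2\ge0\quad\text{on }\overline\Omega .$$
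For a large $T$ independent of $x_0$, the function $\varphi-T\ell$ is a strict classical subsolution and $\varphi+T\ell$ is a strict classical supersolution. Hence $|u-\varphi|\le T\ell$. It follows that $|u(x)-u(y)|\le K_0|x-y|$ for some $K_0$ whenever $x$ or $y$ lies on $\partial\Omega$.

Let $\Omega\subset B_R(0)$ and define
$$E(K)=\max_{x,y\in\overline\Omega}\{u(x)-u(y)-K|x-y|\}\ge0 .$$
By uniform continuity, $E(K)$ decreases to $0$ as $K\to\infty$.

Take $K\ge K_0$ so large that $\delta=E(K)/R^2\le1$, and suppose $\delta>0$. With $q=\frac\delta2(|x|^2-R^2)$, the function $u(x)+q(x)-u(y)-K|x-y|$ has a positive maximum. At a maximum point,
$$K|x-y|<u(x)-u(y)\le E(K/2)+\tfrac K2|x-y| .$$
So $x$ and $y$ are distinct interior points with $|x-y|\le2E(K/2)/K$. Lemma 2(b), applied in the radial direction, gives $\delta/3\le\psi(y)-\psi(x)$. Therefore, for all large $K$,
$$E(K)\le C\big(E(K/2)/K\big)^\alpha .$$

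The numbers $a_j=2^{j\alpha/(1-\alpha)}E(2^j)$ thus satisfy $a_j\le C'a_{j-1}^\alpha$ for large $j$, so they are bounded. Hence, for $K\geq1$,
$$u(x)-u(y)\le K|x-y|+C''K^{-\alpha/(1-\alpha)} .$$
For $0<|x-y|\le1$, take $K=|x-y|^{\alpha-1}$. ∎

## References

[B] K. K. Brustad, *Counterexamples to the comparison principle in the special Lagrangian potential equation*, arXiv:2206.09373.

[BMS] A. Bhattacharya, C. Mooney, R. Shankar, *Gradient estimates for the Lagrangian mean curvature equation with critical and supercritical phase*, arXiv:2205.13096.

[BO] A. Bhattacharya, W. J. Ogden, *Nonuniqueness of solutions to the Lagrangian mean curvature equation*, arXiv:2608.22114.

[CIL] M. G. Crandall, H. Ishii, P.-L. Lions, *User's guide to viscosity solutions of second order partial differential equations*, Bull. Amer. Math. Soc. 27 (1992), 1–67.

[CP] M. Cirant, K. R. Payne, *Comparison principles for viscosity solutions of elliptic branches of fully nonlinear equations independent of the gradient*, arXiv:2001.09658.

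[CZZ] R. Chen, X. Zhou, R. Zhu, *Gradient estimates for the Lagrangian mean curvature equation with Lipschitz critical phase*, arXiv:2609.06692.

[D] Q. Ding, *Hessian estimates for Lagrangian mean curvature equation with Lipschitz critical and supercritical phases*, arXiv:2411.07511.

[DDT] S. Dinew, H.-S. Do, T. D. Tô, *A viscosity approach to the Dirichlet problem for degenerate complex Hessian type equations*, arXiv:1712.08572.

[FLW] Z. Fan, C. Li, Z. Wang, *Failure of interior Hölder and gradient estimates for the subcritical special Lagrangian equation*, arXiv:2609.01531.

[GT] D. Gilbarg, N. S. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer, 1983.

[HL1] F. R. Harvey, H. B. Lawson, Jr., *Dirichlet duality and the nonlinear Dirichlet problem*, Comm. Pure Appl. Math. 62 (2009), 396–443.

[HL2] F. R. Harvey, H. B. Lawson, Jr., *Pseudoconvexity for the special Lagrangian potential equation*, arXiv:2001.09818.

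[W] J. B. Walsh, *Continuity of envelopes of plurisubharmonic functions*, J. Math. Mech. 18 (1968), 143–148.

[Y] Y. Yuan, *A Bernstein problem for special Lagrangian equations*, Invent. Math. 150 (2002), 117–125.
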